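\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\N}{\mathbb N}
\newcommand*{\K}{\mathrm K}
\newcommand*{\KK}{\mathrm{KK}}
\newcommand*{\KX}{\mathrm{KX}}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\bv}{\mathfrak c}
\newcommand*{\vv}{\bar{\mathfrak c}}
\newcommand*{\fs}{\mathfrak s}
\newcommand*{\fq}{\mathfrak q}
\newcommand*{\bd}{\mathbf d}
\newcommand*{\cA}{\mathcal A}
\newcommand*{\cS}{\mathcal S}
\newcommand*{\cY}{\mathcal Y}
\newcommand*{\CI}{\langle\mathcal{CI}\rangle}
\newcommand*{\Dirac}{\mathsf D}
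\newcommand*{\Proj}{\mathsf P}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{A coarse characterization of groups with a dual Dirac morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We introduce a $\K$-theoretic version of Yu's property~A.  It implies
  that the coarse co-assembly map of Emerson and Meyer is an
  isomorphism, for all coefficients and without bounded geometry.  A
  countable group has this property if and only if it has a dual Dirac
  morphism.  We also determine which Banach spaces can replace Hilbert
  space in the isomorphism theorem, and we show that the co-assembly
  map fails to be injective for standard expanders.
\end{abstract}

\maketitle

\section{Introduction}

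Emerson and Meyer prove in~\cite{EM06} that their coarse co-assembly map
$$
\mu^*_{X,D}\colon \tilde\K_{*+1}(\bv(X,D))\to\KX^*(X,D)
$$
is an isomorphism if $X$ is a countable group that uniformly embeds in a
Hilbert space.  They do so by constructing a dual Dirac morphism, and
they ask for an argument that covers all embeddable coarse spaces.  We
replace embeddability by a weaker coarse property, called (KA), and
prove that
\begin{enumerate}[(1)]
\item $\mu^*_{X,D}$ is an isomorphism for every unbounded, countably
  generated coarse space with property (KA) and every $C^*$-algebra $D$
  (Theorem~\ref{thm:spaces});
\item a countable group has a dual Dirac morphism \emph{if and only if}
  it has property (KA) (Theorem~\ref{thm:groups});
\item co-assembly is an isomorphism for all spaces that uniformly embed
  in an infinite dimensional Banach space $E$ \emph{if and only if} the
  odd dimensional subspaces of $E$ have equi-uniformly continuous Bott
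  projections on their unit spheres (Theorem~\ref{thm:Banach});
\item a group with a dual Dirac morphism satisfies the coarse
  Baum-Connes conjecture (Theorem~\ref{thm:CBC});
\item a group that contains an expander has no dual Dirac morphism, and
  $\mu^*$ is not injective for regular expanders of even degree and
  large girth (Section~\ref{sec:expanders}).
\end{enumerate}
The first statement answers the question above.  The last one answers
the question in~\cite{EM06} about the standard counter-examples to the
coarse Baum-Connes conjecture.

The existence of a dual Dirac morphism is known to be a coarse invariant
among torsion free groups with finite dimensional classifying space
(\cite{EM07}).  By~(2), this holds for all countable groups, and the
property even passes to uniformly embedded groups.  Further computations
of $\K_*(\bv(X))$, for spaces with good boundaries, are due to Willett
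(\cite{Willett}).

The condition in~(3), which we call property (K), follows from
Property~(H) of Kasparov and Yu.  They prove the strong Novikov
conjecture for groups that embed in a space with Property~(H)
(\cite{KY}), and Chen, Wang and Yu prove the coarse Novikov conjecture
for such spaces of bounded geometry (\cite{CWY}).  Tian and Yu obtain the
rational strong Novikov conjecture for embeddings of finite complexity
into $\ell^2$-sums of Property~(H) spaces (\cite{TY}).  All these
hypotheses imply (KA).  For the groups concerned we therefore get a dual
Dirac morphism, split injectivity of the assembly map with arbitrary
coefficients, and the coarse Baum-Connes conjecture.  Surjectivity of
coarse assembly was known for subspaces of $\ell^p$ (\cite{WXYZ}).

Our proofs use several existing ideas.  Localization by slowly varying
Bott elements and cutting a space into annuli go back to Yu
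(\cite{Yu00}).  Averaging over probability measures comes from
\cite{Hig00,STY}, and its use with Banach spaces from~\cite{KY}.  The
algebras in Section~\ref{sec:groups} are modelled on~\cite{HKT}.
Proposition~\ref{pro:expander} is a $\K$-theoretic form of the degree
argument of~\cite{Braga}, which shows that expanders prevent
Property~(H); it is also related to the counter-examples of~\cite{HLS}.
A group without a dual Dirac morphism also results from the recently
announced failure of Baum-Connes injectivity (\cite{OAI}).

We do not know whether uniformly convex Banach spaces have property (K).
This would imply that none of them contains an expander.  Nor do we know
whether (K) is strictly weaker than~(H).  For an individual coarse space,
(KA) is sufficient but not necessary in~(1), since both sides of $\mu^*$
vanish for any space $Y\times[0,\infty)$.

\section{A K-theoretic version of property A}

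We keep the notation of~\cite{EM06}.  Every countably generated coarse
space is coarsely equivalent to a metric space with finite balls
(\cite[Section~2]{EM06}), and \emph{space} will mean such a metric space.
Countable groups carry proper left invariant metrics.  We let
$S=C_0(-1,1)$.  We often use that, for fixed $h\in C_0(\R)$, the norm
$\norm{h(b)-h(b')}$ tends to $0$ with $\norm{b-b'}$, uniformly for
self-adjoint operators $b,b'$, bounded or not.  This is clear for
resolvents, which generate $C_0(\R)$.

\begin{defn}
  Let $A$ be a separable nuclear $C^*$-algebra.  A \emph{Bott operator}
  for $A$ is a self-adjoint multiplier $b$ with $\norm b\le1$ and
  $1-b^2\in A$ such that $\theta_b\colon S\to A$, $h\mapsto h(b)$, is a
  $\KK$-equivalence.
\end{defn}

If $b'$ is a self-adjoint contraction with $b'-b\in A$, the segment from
$b$ to $b'$ gives a homotopy from $\theta_b$ to $\theta_{b'}$.  So $b'$
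is a Bott operator as well.

\begin{defn}\label{def:KA}
  A space $X$ has \emph{property (KA)} if for all $\epsilon,r>0$ there
  is $\rho>0$ such that the following holds.  For every finite
  $F\subseteq X$ there are a separable nuclear $C^*$-algebra $A$, Bott
  operators $b_x$ for $A$ and central multipliers $0\le k_x\le1$ of $A$,
  indexed by $x\in F$, such that
  \begin{enumerate}[(1)]
  \item $b_x-b_y\in A$ for all $x,y$, and $\norm{b_x-b_y}\le\epsilon$ if
    $d(x,y)\le r$;
  \item $k_x(1-b_x^2)=1-b_x^2$;
  \item $k_xk_y=0$ if $d(x,y)>\rho$.
  \end{enumerate}
\end{defn}

Thus the slowly varying, localized probability measures of property~A
are replaced by slowly varying, localized generators of $\K_1(A)$.  If
$X$ uniformly embeds in a space with (KA), then $X$ has (KA), because we
can pull back the data.  In particular, (KA) is a coarse invariant.
Replacing $k_x$ by $\max\{k_y\mid d(x,y)\le r\}$ and $\rho$ by
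$\rho+2r$, we may and always will assume that
\begin{equation}\label{eq:enlarged}
  k_x(1-b_y^2)=1-b_y^2\qquad\text{if }d(x,y)\le r.
\end{equation}

\begin{ex}\label{ex:normed}
  Let $V$ be a real normed space of odd finite dimension, with unit
  sphere $S_V$.  A \emph{Bott projection} on $V$ is a continuous,
  projection valued map $p\colon S_V\to M_N(\C)$, for any $N$, that
  generates $\tilde\K^0(S_V)\cong\Z$.  Let
  $$
  b(v)=\min(1,\norm v)\,\bigl(2p(v/\norm v)-1\bigr).
  $$
  The unitary $-\exp(\pi ib)$ represents the image of $[p]$ under the
  boundary isomorphism $\tilde\K^0(S_V)\to\K^1(V)$.  By the universal
  coefficient theorem, $b$ is a Bott operator for $A=C_0(V,M_N)$.  Given
  $f\colon F\to V$, put
  $$
  b_x(v)=b(v-f(x)),\qquad k_x(v)=\min\bigl(1,(2-\norm{v-f(x)})_+\bigr).
  $$
  Then $b_x-b_y\in A$ because $p$ is uniformly continuous.  Hence all
  conditions of Definition~\ref{def:KA} hold provided that
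  $\norm{b_x-b_y}\le\epsilon$ for $d(x,y)\le r$ and
  $\norm{f(x)-f(y)}\ge4$ for $d(x,y)>\rho$.
\end{ex}

\begin{defn}
  An infinite dimensional real Banach space $E$ has \emph{property (K)}
  if for every $\epsilon>0$ there is $\delta>0$ such that each subspace
  of odd finite dimension has a Bott projection $p$ with
  $\norm{p(u)-p(u')}\le\epsilon$ for $\norm{u-u'}\le\delta$.
\end{defn}

\begin{prop}\label{pro:K}
  A space that uniformly embeds in a Banach space with property (K) has
  property (KA).
\end{prop}

\begin{proof}
  Take $\epsilon,\delta\le1$ and $p$ as in the definition.  Let
  $\norm{v-v'}\le\epsilon\delta/2$ and $\norm v\ge\norm{v'}$.  If
  $\norm v\le\epsilon$, then $\norm{b(v)-b(v')}\le2\epsilon$.  Otherwise
  $v/\norm v$ and $v'/\norm{v'}$ are $\delta$-close, so
  $\norm{b(v)-b(v')}\le3\epsilon$.  Rescale the embedding $f$ so that
  $\norm{f(x)-f(y)}\le\epsilon\delta/2$ for $d(x,y)\le r$, and choose
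  $\rho$ as in Example~\ref{ex:normed}.  These choices do not depend on
  $F$, and $f(F)$ lies in a subspace of odd finite dimension.
\end{proof}

Recall from~\cite{KY} that $E$ has \emph{Property (H)} if there are an
increasing sequence of finite dimensional subspaces with dense union and
a uniformly continuous map $\psi$ from the unit sphere of this union to
a Hilbert space that sends the sphere of each subspace, with degree
$\pm1$, onto a Euclidean unit sphere of the same dimension.  Examples are
Hilbert spaces, Schatten classes, separable Banach lattices of finite
cotype (\cite{CW}), and separable spaces whose sphere embeds uniformly
continuously, with uniformly continuous inverse, in a Hilbert space
(\cite{CWZ}).

\begin{prop}\label{pro:H}
  Let $E_j$ be Banach spaces with Property (H) maps $\psi_j$, and let
  $f=(f_j)$ be a uniform embedding of $X$ in their $\ell^2$-sum.  Suppose
  there is $N$ such that $\psi_j$ is $L_j$-Lipschitz for $j>N$ and
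  $$
  \sup_{d(x,y)\le r}\ \sum_{j>N}(L_j+1)^2\norm{f_j(x)-f_j(y)}^2<\infty
  \qquad\text{for all }r.
  $$
  Then $X$ has property (KA).
\end{prop}

This covers any uniform embedding in a single space with Property (H),
as well as the embeddings of groups with finite complexity
of~\cite{TY}.

\begin{proof}
  Given $F$, we truncate and perturb $f|_F$ so that it takes values in a
  finite sum $V=\bigoplus V_j$ of the distinguished subspaces, changing
  distances and the sums above by at most $1$.  We add a summand $\R$ if
  $\dim V$ is even.  The positively homogeneous extensions of the
  $\psi_j$, and the identity on $\R$, combine to a norm preserving map
  $\Psi$ of degree $\pm1$ from $V$ to a Euclidean space.  Let $c$ be an
  irreducible Clifford multiplication with $c(w)=c(w)^*$ and
  $c(w)^2=\norm w^2$.  Then $(1+c\circ\Psi)/2$ is a Bott projection, and
  $b(v)=c(\Psi v)/\max(1,\norm v)$.

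  The extension of $\psi_j$ is $(2L_j+1)$-Lipschitz for $j>N$.  For
  $j\le N$ it has a modulus of continuity $\omega_j$ on the ball of
  radius $2$.  By homogeneity, for $\norm u\le1$ and all $v$,
  $$
  \norm{b(v+u)-b(v)}\le\norm u+\Bigl(\sum_{j\le N}\omega_j(\norm u)^2
  +\sum_{j>N}(2L_j+1)^2\norm{u_j}^2\Bigr)^{1/2}.
  $$
  For $u=(f(x)-f(y))/R$ with $d(x,y)\le r$, this tends to $0$ as
  $R\to\infty$, uniformly in $F$, $x$ and $y$.  Apply
  Example~\ref{ex:normed} to $f/R$ with $R$ large.
\end{proof}

\section{Reduction to sparse spaces}

We fix a $C^*$-algebra $D$ and an unbounded space $X$, and let
$B=D\otimes\Comp$.  Let $P(X)$ be the simplicial complex of finitely
supported probability measures on $X$, filtered by the Rips complexes
$P_r(X)$.  The map $\mu^*_{X,D}$ comes from the boundary map of the
extension of $\sigma$-$C^*$-algebras
\begin{equation}\label{eq:ext}
  0\to C_0(P(X),B)\to\vv(P(X),D)\to\bv(X,D)\to0.
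\end{equation}
It is invertible if and only if the constant functions induce an
isomorphism $\K_*(D)\to\K_*(\vv(P(X),D))$.  We use that $\K$-theory for
$\sigma$-$C^*$-algebras is homotopy invariant and has six-term and Milnor
sequences (\cite{Phillips}).

We call a space \emph{sparse} if it is a disjoint union of non-empty
finite sets $X_n$, $n\in\N$, with $d(X_n,X\setminus X_n)\to\infty$.

\begin{prop}\label{pro:reduction}
  If $\mu^*_{Y,D}$ is an isomorphism for all sparse subspaces
  $Y\subseteq X$, then so is $\mu^*_{X,D}$.
\end{prop}

We need an extension lemma.  Fix $x_0\in X$ and let $\abs x=d(x,x_0)$.

\begin{lemma}\label{lem:onto}
  Let $\cY\subseteq P(X)$ be a subcomplex with unbounded vertex set $Y$,
  filtered by the sets $\cY\cap P_r(X)$.  Then the restriction map
  $\vv(P(X),D)\to\vv(\cY,D)$ is surjective.
\end{lemma}

\begin{proof}
  Restriction is surjective on the ideals in~\eqref{eq:ext}, by Tietze's
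  theorem applied successively on the $P_r(X)$.  It remains to extend a
  bounded function $\varphi\colon Y\to B$ of vanishing variation to $X$.
  Choose a non-decreasing, unbounded, $1$-Lipschitz function
  $\lambda\ge1$ with $\lambda(t)=o(t)$ that grows so slowly that
  $$
  \sup\{\norm{\varphi(y)-\varphi(y')}\mid \abs y\ge t/2,\
  d(y,y')\le4\lambda(t)\}\to0\qquad(t\to\infty).
  $$
  Let $\pi(x)$ be a point of $Y$ nearest to $x$.  The function
  $(1-d(x,Y)/\lambda(\abs x))_+$ has vanishing variation, and the
  variation of $\varphi\circ\pi$ tends to $0$ at infinity on its support.
  Their product is the desired extension.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:reduction}]
  Choose values $a_n$ of $\abs{\,\cdot\,}$ with $a_1=0$ and
  $a_{n+1}\ge a_n+3n$.  Let $X'$ and $X''$ be the unions of the annuli
  $\{a_n-n\le\abs x\le a_{n+1}+n\}$ for odd and even $n$, respectively.
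  Then $X'$, $X''$ and $X'\cap X''$ are sparse.  For each $r$, all but
  finitely many sets of diameter at most $r$ lie in $X'$ or in $X''$.

  Let $\cY=P(X')\cup P(X'')$, and omit $D$ from the notation.  By the
  last observation, $\vv(\cY)$ is the pull-back of $\vv(P(X'))$ and
  $\vv(P(X''))$ over $\vv(P(X'\cap X''))$.  The map
  $\vv(P(X'))\to\vv(P(X'\cap X''))$ is surjective by
  Lemma~\ref{lem:onto} and a $\K$-theory isomorphism by hypothesis.  So
  its kernel has trivial $\K$-theory.  The surjection
  $\vv(\cY)\to\vv(P(X''))$ has the same kernel, whence
  $\K_*(\vv(\cY))\cong\K_*(D)$.

  Each $P_r(X)$ has only finitely many simplices outside $\cY$.  Hence
  the kernel of the surjection $\vv(P(X))\to\vv(\cY)$ consists of all
  continuous functions $P(X)\to B$ that vanish on $\cY$, with the
  topology of uniform convergence on finite subcomplexes.  Both $P(X)$
  and $\cY$ are contractible, so $\cY$ is a strong deformation retract
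  of $P(X)$.  Thus this kernel is contractible, and
  $\K_*(\vv(P(X)))\cong\K_*(D)$.
\end{proof}

Now let $X=\bigsqcup X_n$ be sparse and put
$$
\fq_r=\prod_n C(P_r(X_n),B)\Big/\bigoplus_n C(P_r(X_n),B).
$$
Since $\K$-theory commutes with products of stable $C^*$-algebras
(\cite[Section~2.7]{WY}), classes in $\K_*(\fq_r)$ are sequences of
classes in $\K_*(C(P_r(X_n),B))$, modulo finitely supported sequences.
Affine extension from the vertices defines $*$-homomorphisms
$\iota_r\colon\bv(X,D)\to\fq_r$ and hence a map
$$
\iota\colon\K_*(\bv(X,D))\to\varprojlim\K_*(\fq_r).
$$

\begin{lemma}\label{lem:sparse}
  The co-assembly map on $\tilde\K_*(\bv(X,D))$ is injective or
  surjective if and only if $\iota$ is so in the same degree.
\end{lemma}

\begin{proof}
  Choose an increasing sequence $n(r)$ with $d(X_n,X\setminus X_n)>r$ for
  $n>n(r)$.  The complexes
  $$
  \cY_r=P(X_1\cup\dots\cup X_{n(r)})\sqcup\bigsqcup_{n>n(r)}P_r(X_n)
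  $$
  form a filtration of $P(X)$ cofinal with the given one.  So
  \eqref{eq:ext} maps to the inverse limit of the extensions
  $0\to C_0(\cY_r,B)\to C_b(\cY_r,B)\to\fq_r\to0$.  This limit is exact
  because all connecting maps are surjective.

  Let $H_{n,r}=\K_*(C(P_r(X_n),B))$ for $n>n(r)$, and $H_{n,r}=0$
  otherwise.  Splitting off the constants gives an isomorphism of
  inverse systems
  $$
  \K_*(C_b(\cY_r,B))\cong\K_*(D)\oplus\prod_nH_{n,r}.
  $$
  For fixed $n$, the system $H_{n,r}$ is eventually zero.  Hence
  $\varprojlim$ and $\varprojlim^1$ vanish on $\prod_nH_{n,r}$, and
  $\varprojlim^1$ vanishes on its quotient $\K_*(\fq_r)$.  The constants
  inject into $\K_*(\fq_r)$, as we see by evaluating at vertices.  The
  Milnor and six-term sequences now give an exact sequence
  $$
  0\to\K_*(D)\to\varprojlim\K_*(\fq_r)\xrightarrow{\ \partial\ }
  \KX^{*-1}(X,D)\to0.
  $$
  By naturality, $\mu^*_{X,D}$ is induced by $\partial\circ\iota$.
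\end{proof}

\section{The isomorphism theorem}

\begin{thm}\label{thm:spaces}
  Let $X$ be an unbounded space with property (KA).  Then $\mu^*_{X,D}$
  is an isomorphism for every $C^*$-algebra $D$.
\end{thm}

We shall invert $\iota$ at the cost of introducing coefficients, and we
first explain how to remove them again.  Let $X=\bigsqcup X_n$ be sparse
and let $A=(A_n)$ be a sequence of separable nuclear $C^*$-algebras.  For
$\varphi_n\colon X_n\to A_n\otimes B$, let $\Var_r\varphi_n$ be the
maximum of $\norm{\varphi_n(x)-\varphi_n(y)}$ for $d(x,y)\le r$.  Let
$\fs(A)$ be the algebra of bounded sequences $(\varphi_n)$ with
$\Var_r\varphi_n\to0$ for all $r$, modulo null sequences.  For $A_n=\C$
this is $\fs=\bv(X,D)$.  Define $\fq_r(A)$ and
$\iota_r\colon\fs(A)\to\fq_r(A)$ as before, with coefficients
$A_n\otimes B$.

\begin{lemma}\label{lem:coeff}
  The evaluation maps $\fs(C[0,1]\otimes A)\to\fs(A)$ at $0$ and $1$
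  agree on $\K$-theory.  If $\theta_n\colon S\to A_n$ are
  $*$-homomorphisms that are $\KK$-equivalences, then
  $$
  \theta\colon S\otimes\fs\to\fs(A),\qquad
  h\otimes\varphi\mapsto(\theta_n(h)\otimes\varphi_n),
  $$
  is an isomorphism on $\K$-theory.  The same statements hold for
  $\fq_r$.
\end{lemma}

\begin{proof}
  The functor $A'\mapsto\K_*(\bv(X,A'\otimes D))$ on separable
  $C^*$-algebras is stable and split exact.  So it is homotopy invariant
  and factors through $\KK$ (\cite{Hig87,Hig88}; see also
  \cite[Section~7]{EM06}).  The algebra $\fs(A)$ is a natural retract of
  $\bv(X,(\bigoplus A_n)\otimes D)$: the retraction projects the values
  on $X_n$ to the $n$th summand.  This proves the first claim.  Since
  $\bigoplus\theta_n$ is a $\KK$-equivalence, it also shows that the
  $\theta_n$ induce an isomorphism
  $\K_*(\bv(X,S\otimes D))\to\K_*(\fs(A))$.  Finally,
  $S\otimes\bv(X,D)\to\bv(X,S\otimes D)$ is a $\K$-theory isomorphism, by
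  the Five Lemma for the cone extension of $\C$.  That extension stays
  exact because it has a completely positive section.  For $\fq_r$,
  everything can be checked termwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spaces}]
  By Proposition~\ref{pro:reduction} and Lemma~\ref{lem:sparse}, we may
  assume that $X$ is sparse and must show that $\iota$ is bijective.

  Let $\bd=(d_n)$ be a sequence of integers tending to $\infty$.  Define
  $\fq_\bd$ like $\fq_r$, using $P_{d_n}(X_n)$, and let
  $\res_r\colon\fq_\bd\to\fq_r$ be the restriction.  The condition
  $\Var_{d_n}\varphi_n\to0$ defines a subalgebra $\fs_\bd\subseteq\fs$,
  and affine extension gives a $*$-homomorphism
  $\iota_\bd\colon\fs_\bd\to\fq_\bd$.  By a diagonal argument, every
  separable subalgebra of $\fs$ lies in some $\fs_\bd$.

  Given $\bd$, let $\epsilon_n\to0$ and $r_n\to\infty$ so slowly that the
  corresponding numbers $\rho_n$ in Definition~\ref{def:KA} satisfy
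  $\rho_n\le d_n$ for almost all $n$.  The other $n$ can be ignored.
  Applying the definition to $F=X_n$, we get $A_n$ and $b_x,k_x$ for
  $x\in X_n$.  Fix $x_n\in X_n$ and let $\theta_n=\theta_{b_{x_n}}$.

  Let $\Omega_n$ be the set of points $v=(v_x)$ in the joint spectrum of
  $(k_x)_{x\in X_n}$ with $\max v_x=1$.  The ideal $A_n'\subseteq A_n$
  generated by the elements $1-b_x^2$ is a $C(\Omega_n)$-algebra.  By
  condition~(3), the formula $g(v)=\sum v_x\delta_x/\sum v_x$ defines a
  continuous map $g\colon\Omega_n\to P_{d_n}(X_n)$.  For $a\in A_n'$ and
  $\varphi\in C(P_{d_n}(X_n),B)$, we write $a\cdot\varphi(g)$ for the
  element of $A_n'\otimes B$ with value $a_v\otimes\varphi(g(v))$ at $v$.
  Define a $*$-homomorphism
  $$
  \tau\colon S\otimes\fq_\bd\to\fs(A),\qquad
  \tau(h\otimes\varphi)_n(x)=h(b_x)\cdot\varphi_n(g).
  $$
  The variation condition holds because only $h(b_x)$ depends on $x$.  We
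  claim that on $\K$-theory
  \begin{equation}\label{eq:inverse}
    \iota_r\circ\tau=\theta\circ(1\otimes\res_r),\qquad
    \tau\circ(1\otimes\iota_\bd)=\theta|_{S\otimes\fs_\bd}.
  \end{equation}

  Let $b_{x,s}=(1-s)b_x+sb_{x_n}$.  For the first identity, take $n$ with
  $r_n\ge r$ and consider, for $y\in P_r(X_n)$ and $s\in[0,1]$,
  $$
  \sum_xy(x)\,h(b_x)\cdot\varphi_n((1-s)g+sy)
  \qquad\text{and}\qquad
  \sum_xy(x)\,h(b_{x,s})\otimes\varphi_n(y).
  $$
  If $x\in\supp y$ and $h(b_x)_v\ne0$, then $\supp y\subseteq\supp g(v)$
  by~\eqref{eq:enlarged}.  So the first expression only involves points
  of $P_{d_n}(X_n)$.  It is continuous in $(y,s)$, as we see by extending
  $\varphi_n$ to $P(X_n)$.  The elements $h(b_{x,s})$ for $x\in\supp y$
  differ by $o(1)$, uniformly in $y$ and $s$.  Hence both expressions
  define $*$-homomorphisms $S\otimes\fq_\bd\to\fq_r(C[0,1]\otimes A)$.
  Together they join $\iota_r\tau$ to $\theta(1\otimes\res_r)$.

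  For the second identity, note that $x\in\supp g(v)$ whenever
  $h(b_x)_v\neq0$.  So for $\varphi\in\fs_\bd$,
  $$
  \norm{h(b_x)\cdot\varphi_n(g)-h(b_x)\otimes\varphi_n(x)}
  \le\norm h\Var_{d_n}\varphi_n\to0.
  $$
  The formula $h(b_{x,s})\otimes\varphi_n(x)$ defines a $*$-homomorphism
  into $\fs(C[0,1]\otimes A)$, because
  $\norm{b_{x,s}-b_{y,s}}\le\norm{b_x-b_y}$.  Lemma~\ref{lem:coeff} now
  gives~\eqref{eq:inverse}.

  We suppress the suspension isomorphism from now on.  Let
  $(\xi^r)\in\varprojlim\K_*(\fq_r)$, and represent $\xi^r$ by a sequence
  $(\xi_n^r)$.  Choose $d_n\to\infty$ so slowly that $\xi^{d_n}_n$
  restricts to $\xi^r_n$ for all $r\le d_n$.  Then
  $\xi'=(\xi_n^{d_n})\in\K_*(\fq_\bd)$ satisfies $\res_r\xi'=\xi^r$.  By
  \eqref{eq:inverse} and Lemma~\ref{lem:coeff}, $\theta^{-1}\tau(\xi')$
  is a preimage of $(\xi^r)$ under $\iota$.

  Finally, suppose that $\iota(\xi)=0$, and represent $\xi$ in
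  $\K_*(\fs_\bd)$ for some $\bd$.  For each $r$, almost all terms of
  $\iota_\bd(\xi)$ vanish on $P_r(X_n)$.  Replacing $\bd$ by a more
  slowly growing sequence, we achieve $\iota_\bd(\xi)=0$.  Then
  $\theta(\xi)=0$ by~\eqref{eq:inverse}, so $\xi=0$.
\end{proof}

For embeddings in Banach spaces there is a converse.

\begin{thm}\label{thm:Banach}
  For an infinite dimensional real Banach space $E$, the following are
  equivalent:
  \begin{enumerate}[(1)]
  \item $E$ has property (K);
  \item every space that uniformly embeds in $E$ has property (KA);
  \item $\mu^*_{X,D}$ is an isomorphism for all $D$ and all unbounded
    spaces $X$ that uniformly embed in $E$;
  \item $\mu^*_{X,\C}$ is surjective for every sparse space
    $X\subseteq E$.
  \end{enumerate}
  They hold if $E$ has Property (H).
\end{thm}

\begin{proof}
  By Propositions \ref{pro:K} and~\ref{pro:H} and
  Theorem~\ref{thm:spaces}, it remains to deduce (1) from~(4).  If (1)
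  fails, there are $\epsilon>0$ and odd dimensional subspaces $V_n$ such
  that no Bott projection on $V_n$ varies by at most $\epsilon$ on all
  pairs at distance at most $1/n$.  Choose finite sets
  $X_n\subseteq nS_{V_n}$ whose open unit balls cover $nS_{V_n}$.
  Suitable translates of the $X_n$ form a sparse space $X\subseteq E$.

  For $n>r$, the affine extension of the inclusion maps $P_r(X_n)$ into
  $V_n\setminus\{0\}$.  Choose $\xi_n\in\K^0(V_n\setminus\{0\})$
  generating the reduced group.  The pull-backs of the $\xi_n$ define an
  element of $\varprojlim\K_0(\fq_r)$.  By (4) and
  Lemma~\ref{lem:sparse}, it equals $\iota([p]-[1_k])$ for a projection
  $p\in1_k+M_m(\bv(X))$.  Lift $p$ to self-adjoint functions
  $p_n\colon X_n\to1_k+M_m(\Comp)$ and extend them affinely.

  A partition of unity subordinate to the unit balls gives a map
  $g_n\colon nS_{V_n}\to P_2(X_n)$.  Its composite with the map to
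  $V_n\setminus\{0\}$ is linearly homotopic to the inclusion.  Therefore
  $p_n\circ g_n$ is within $o(1)$ of a projection valued function that
  generates $\tilde\K^0(nS_{V_n})$.  On pairs at distance at most $1$,
  it varies by at most $\Var_3p_n=o(1)$.  Its range is compact, so a
  further small perturbation makes it the direct sum of a constant
  projection and a matrix valued one.  For large $n$, rescaling gives a
  Bott projection that contradicts the choice of $V_n$.
\end{proof}

\section{Groups which have a dual Dirac morphism}
\label{sec:groups}

We use the following notions and facts from~\cite{MN}.  A morphism in
$\KK^G$ is a \emph{weak equivalence} if it is invertible in $\KK^H$ for
all finite subgroups $H$.  The localizing subcategory $\CI$ generated by
the compactly induced algebras contains all proper $G$-$C^*$-algebras.
For $Q\in\CI$, the functor $\KK^G(Q,\cdot)$ inverts weak equivalences.
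There is a weak equivalence $\Dirac\colon\Proj\to\C$ with $\Proj\in\CI$,
and a \emph{dual Dirac morphism} is a left inverse of $\Dirac$.  If one
exists, the natural map $\KK^G(A,Q)\to\mathrm{RKK}^G(\underline EG;A,Q)$
is bijective for all $A$ and all $Q\in\CI$.

\begin{thm}\label{thm:groups}
  A countable group has a dual Dirac morphism if and only if it has
  property (KA).
\end{thm}

\begin{cor}
  A countable group $G$ has a dual Dirac morphism if it uniformly embeds
  in a countable group that has one, or in a Banach space with property
  (K), or if it has an embedding as in Proposition~\ref{pro:H}.  In each
  case, the Baum-Connes assembly map for $G$ is split injective for all
  coefficients.  Moreover, $\mu^*_{X,D}$ is an isomorphism for every
  unbounded space $X$ that uniformly embeds in such a group.
\end{cor}

We begin with the algebras needed in the proof.  Let $I$ be a countable
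free $G$-set.  For $i\in I$, let $A_i$ be a separable nuclear
$C^*$-algebra with an unbounded self-adjoint multiplier $C_i$ such that
$h\mapsto h(C_i)$ is a $\KK$-equivalence $C_0(\R)\to A_i$.  We assume
that $(A_i,C_i)$ only depends on the orbit of $i$.  Let $\cS$ be
$C_0(\R)$, graded by parity, with coordinate function $T$.  For finite
$F\subseteq I$, let $e_i$ be the generators of the complex Clifford
algebra $\mathrm{Cl}(\R^F)$ and put
$$
\cA_F=\bigl(\cS\mathbin{\hat\otimes}\mathrm{Cl}(\R^F)\bigr)\otimes
\bigotimes_{i\in F}A_i.
$$
For $F\subseteq F'$, we map $\cA_F$ to $\cA_{F'}$ by substituting
$T+\sum_{i\in F'\setminus F}C_ie_i$ for $T$, as in~\cite{HKT}.  The group
$G$ acts on the inductive limit $\cA_I$ by permuting the factors.  We now
forget all gradings.

\begin{lemma}\label{lem:theta}
  The canonical map $\theta_I\colon\cS=\cA_\emptyset\to\cA_I$ is a weak
  equivalence.
\end{lemma}

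\begin{proof}
  Let $H$ be a finite subgroup and $F$ be $H$-invariant.  The map
  $\cS\to\cA_F$ is the Bott map
  $\cS\to\cS\mathbin{\hat\otimes}C_0(\R^F,\mathrm{Cl}(\R^F))$, followed
  by the tensor product of the maps $C_0(\R)\to A_i$.  The Bott map is
  invertible in $\KK^H$ by equivariant Bott periodicity (\cite{HKT,HK}).
  So is the second map: if a $*$-homomorphism of separable
  $C^*$-algebras is a $\KK$-equivalence, then its tensor power over a
  finite $H$-set is a $\KK^H$-equivalence (\cite[Section~2]{CEKN},
  following Izumi).  Since all algebras are nuclear, $\cA_I$ is the
  homotopy colimit of the $\cA_F$ in $\KK^H$ (\cite[Section~2]{MN}).
\end{proof}

Let $w>0$, and let $D_i$ be bounded self-adjoint perturbations of
positive multiples of $C_i$, with $D_i=wC_i$ for almost all $i$.  Then
$h(wT+\sum_{i\in I}D_ie_i)\in\cA_I$ is defined for $h\in C_0(\R)$: we
restrict the sum to a large finite set $F$ and compute in $\cA_F$.

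For $I=G$, $A_g=C_0(\R)$ and $C_g$ the coordinate function $z_g$, we get
the algebra $\cA_G$ of the real Hilbert space $\ell^2(G)$.  By~\cite{HK},
it is a $G$-$C_0(\bar Z)$-algebra for the second countable, locally
compact space $\bar Z=[0,\infty)\times\ell^2(G)$.  The topology on pairs
$(u,z)$ is generated by the functions $z_g$ and $u^2+\norm z^2$.  Let
$$
Z=\{(u,z)\mid u<\norm z\},\qquad J=C_0(Z)\cdot\cA_G.
$$
Then $Z$ is the union of the open sets
$U_L=\{2\sum_{g\in L}z_g^2>u^2+\norm z^2\}$ for finite $L\subseteq G$.
Since $gU_L$ meets $U_{L'}$ only if $gL$ meets $L'$, the action on $Z$ is
proper.  So $J$ is a proper algebra.  For $y\in P(G)\subseteq\ell^2(G)$
define
$$
\Theta_y\colon S\to J,\qquad
\Theta_y(h)=h\Bigl(\frac4{\norm y}\Bigl(T+\sum_g(z_g-y_g)e_g\Bigr)\Bigr).
$$
Its values are supported in the compact set
$K_y=\{u^2+\norm{z-y}^2\le\norm y^2/16\}\subseteq Z$.  The family
$\Theta_y$ is equivariant and continuous on each simplex, and the union
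of the $K_y$ over a simplex is compact.  If a subgroup $H$ fixes $y$,
then $\Theta_y\colon S\to\cA_G$ is $H$-equivariantly homotopic to
$\theta_G|_S$: move the translation $y$ to $0$ and the scalar factor
to~$1$.  From now on, the letter $z$ denotes a point of $Z$.

\begin{proof}[Proof of necessity in Theorem~\ref{thm:groups}]
  A cut-off function gives an equivariant map from a locally compact
  model of $\underline EG$ to $P(G)$.  Hence $\Theta$ defines a class in
  $\mathrm{RKK}^G(\underline EG;S,J)$.  If $G$ has a dual Dirac morphism,
  this class comes from $\KK^G(S,J)=\KK^G_1(\C,J)$.  So there is a
  Hilbert $G$-$J$-module $\mathcal E$ with a self-adjoint contraction $F$
  such that $1-F^2$ and all $gF-F$ are compact, and $(\mathcal E,F)$ maps
  to a generator of $\K_1(\cA_G)$.

  Let $A=\Comp(\mathcal E\oplus\cA_G)$.  This is a $G$-$C_0(\bar Z)$-algebra
  Morita equivalent to $\cA_G$.  Then $F_1=F\oplus1$ is a Bott operator
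  for $A$, and $1-F_1^2$ and $gF_1-F_1$ lie in $A_Z=C_0(Z)A$.  The ideal
  $A_Z$ has an asymptotically $G$-invariant approximate unit $(u_m)$ by
  \cite[Lemma~1.4]{Kas}.  The operators $F^{(m)}=(1-u_m)F_1(1-u_m)$
  satisfy $\norm{gF^{(m)}-F^{(m)}}\to0$ for all $g$.

  Let $\psi(t)=\max(-1,\min(1,2t))$.  Given $\epsilon$ and $r$, choose
  $m$ so that $b=\psi(F^{(m)})$ satisfies $\norm{gb-b}\le\epsilon$ for
  $d(g,1)\le r$.  We have $b-F_1\in A_Z$.  The element $1-b^2$ vanishes
  outside the compact subset of $Z$ where $1-(F^{(m)})^2$ has norm at
  least $3/4$.  Choose $k\in C_c(Z,[0,1])$ equal to $1$ on this subset.
  The translates $b_x=xb$ and $k_x=xk$ satisfy conditions (1) and (2) of
  Definition~\ref{def:KA}.  Condition~(3) holds for some $\rho$ because
  $Z$ is proper.
\end{proof}

The converse needs two more lemmas.  The first is a controlled version of
the passage to unbounded cycles in~\cite{BJ}.

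\begin{lemma}\label{lem:unbounded}
  Let $A$ and $(b_x)_{x\in F}$ be as in Definition~\ref{def:KA}.  Let
  $b$ be one of the $b_x$ and put $a_x=b_x-b$.  There is an unbounded
  self-adjoint multiplier $C$ of $A$ such that $h\mapsto h(C)$ is a
  $\KK$-equivalence $C_0(\R)\to A$, and such that $(C+a_x)^2\ge1/2$ in
  every non-degenerate representation of $A$ in which $b_x^2=1$.
\end{lemma}

\begin{proof}
  Choose an approximate unit $(u_m)$ of strictly positive contractions
  that asymptotically commutes with $b$.  Let
  $b'_m=(1-u_m/2)^{1/2}b(1-u_m/2)^{1/2}$.  This is a Bott operator, and
  $1-(b'_m)^2\ge u_m/2$ is strictly positive.  Let
  $\psi\colon(-1,1)\to\R$ be an increasing homeomorphism with
  $\psi(t)=2t$ for $\abs t\le1/2$.  Then $C_m=\psi(b'_m)$ is an unbounded
  self-adjoint multiplier with the first required property.

  We claim that $h(C_m+a_x)-h(b_x)\to0$ for $h\in S$.  Work in the algebra
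  of bounded sequences of multipliers modulo null sequences.  There
  $u=(u_m)$ commutes with $b$ and acts as a unit on $a_x$ and $1-b^2$.  So
  $u$ is central in the unital $C^*$-algebra generated by $u$, $b$ and
  $b_x$.  This algebra contains $R=((C_m-i)^{-1})$, which is a continuous
  function of $(1-u/2)b$.  It also contains
  $((C_m+a_x-i)^{-1})=R(1+a_xR)^{-1}$.  In an irreducible representation
  with $u=1$, the latter element equals $(b_x-i)^{-1}$.  In one with
  $u<1$, we have $a_x=0$, $b_x^2=1$ and $\abs{(1-u/2)b}>1/2$, so both
  terms in the claim vanish.  This proves the claim.

  Take $h$ equal to $1$ on $[-3/4,3/4]$, and let $C=C_m$ with $m$ so large
  that $\norm{h(C+a_x)-h(b_x)}<1$ for all $x\in F$.  If $b_x^2=1$ in a
  representation, then $h(b_x)=0$ there, so the spectrum of $C+a_x$
  misses $[-3/4,3/4]$.
\end{proof}

\begin{lemma}\label{lem:path}
  Let $Q$ be a separable $G$-$C^*$-algebra and $q\in M_2(\C)$ a
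  projection.  Let $(p_t)$ be a continuous path of projections in
  $q+M_2(Q)$ with $gp_t-p_t\to0$ as $t\to\infty$ for all $g$.  Then there
  is $\eta_0\in\KK^G(\C,Q)$ with the following property.  If $H$ is a
  finite subgroup and $(p_t')_{t\ge t_0}$ is a continuous path of
  $H$-invariant projections in $q+M_2(Q)$ with $p_t'-p_t\to0$, then
  $\eta_0$ restricts to $[q]-[p'_{t_0}]$ in $\KK^H(\C,Q)$.
\end{lemma}

\begin{proof}
  Choose $t_k\uparrow\infty$ with $p_{t_{k+1}}-p_{t_k}\to0$.  On
  $\ell^2(\Z)\otimes Q^2$, let $U$ be the shift, and let $p$ be the
  diagonal projection with entries $p_{t_k}$ for $k\ge0$ and $q$ for
  $k<0$.  Then $[U,p]$ and $gp-p$ are compact.  So $pUp+1-p$ is unitary
  and invariant modulo compact operators, and defines $\eta_0$.  Given
  $(p'_t)$, replace the entries of $p$ by $p'_{t_k}$ for $k\ge k_0$ and by
  $q$ for $k<k_0$.  This is a compact perturbation.  For large $k_0$, the
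  operator $pUp$ becomes the direct sum of an invertible operator and the
  compression $qQ^2\to p'_{t_{k_0}}Q^2$, which represents
  $[q]-[p'_{t_{k_0}}]$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:groups}]
  The data provided by (KA) are not equivariant.  We combine their
  translates in a weighted sum of anticommuting operators, which keeps
  the variation small however many translates occur.  We then recover a
  location in $G$ by a majority vote.

  \emph{Step 1: weights.}  Choose continuous $c,s\colon Z\to[0,1]$ such
  that $\sum_gc(g^{-1}z)=1$, $s=1$ on $\supp c$, and the translates of
  $\supp s$ form a locally finite family.  Choose a partition of unity
  $(\alpha_n)_{n\ge1}$ on $[1,\infty)$ and continuous functions
  $0\le\sigma_n\le1$ with $\sigma_n=1$ on $\supp\alpha_n$ and
  $\sigma_n(t)=0$ for $\abs{t-n}\ge2$.  Let $I=\N_{\ge1}\times G$.  For
  $i=(n,g)$ define functions on $Z\times[1,\infty)$ by
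  \begin{gather*}
    c_i=\alpha_n(t)c(g^{-1}z),\qquad s_i=\sigma_n(t)s(g^{-1}z),\\
    w=\Bigl(\sum_js_j^2\Bigr)^{-1/2},\qquad w_i=(c_i+w^2)^{1/2}.
  \end{gather*}
  Call $i$ \emph{active} at $(z,t)$ if $s_i(z,t)>0$.  Locally only
  finitely many indices are active, and $w_i=w$ for the others.  We have
  $\sum c_i=1$ and $\sum w_i^2s_i^2\le2$.

  \emph{Step 2: the algebra.}  Choose an increasing sequence
  $\rho_n\ge n$ such that $\rho_n$ works in Definition~\ref{def:KA},
  including~\eqref{eq:enlarged}, for $\epsilon=1/n$ and $r=n$.  Let
  $\rho(t)=\rho_{\lfloor t\rfloor+2}$.  Let $K_{x,t}$ be the union of the
  $K_y$ for $y$ supported in the ball of radius $\rho(t)$ about $x\in G$.
  It is compact, and $K_{x,t}=xK_{1,t}$.  By local finiteness, there are
  finite sets $L_n\subseteq G$ such that
  \begin{equation}\label{eq:visible}
    z\in K_{x,t},\quad(n,g)\text{ active at }(z,t),\quad
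    d(x,x')\le\rho(t)\quad\Longrightarrow\quad g^{-1}x'\in L_n.
  \end{equation}
  Indeed, we may translate to $x=1$, and only $t<n+2$ matters.

  Apply Definition~\ref{def:KA} and Lemma~\ref{lem:unbounded} to $F=L_n$.
  We get $A_n$, $C_n$ and elements $a^n_x,k^n_x$ for $x\in L_n$.  Put
  $a_x^n=k_x^n=0$ for $x\notin L_n$.  Form $\cA_I$ with
  $(A_i,C_i)=(A_n,C_n)$ for $i=(n,g)$.  Let $a_{i,x}$ and $k_{i,x}$ be the
  copies of $a^n_{g^{-1}x}$ and $k^n_{g^{-1}x}$ in the $i$th factor.  The
  $k_{i,x}$ are central multipliers of $\cA_I$.  In an irreducible
  representation of $J\otimes\cA_I$, the variable $z$ and all $k_{i,x}$
  take definite values.  We make pointwise statements in this sense.

  \emph{Step 3: operators and votes.}  For $x\in G$ put
  $$
  B_x=wT+\sum_iw_i(C_i+s_ia_{i,x})e_i,\qquad m_x=\sum_ic_ik_{i,x}.
  $$
  For a non-empty finite set $\Sigma\subseteq G$, define $B_\Sigma$ like
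  $B_x$, using the average of $a_{i,x}$ over $x\in\Sigma$.  For
  $h\in C_0(\R)$, the element $h(B_\Sigma)\in\cA_I$ depends continuously
  on $(z,t)$.

  If $m_x>1/2$ and $m_{x'}>1/2$, then $c_ik_{i,x}k_{i,x'}\neq0$ for some
  $i$, and hence $d(x,x')\le\rho(t)$.  So wherever some $m_x$ exceeds
  $1/2$, we have a probability measure
  $$
  \nu=\sum_x(m_x-1/2)_+\,\delta_x\Big/\sum_x(m_x-1/2)_+
  \ \in P_{\rho(t)}(G).
  $$

  Let $S'=C_0(-1/4,1/4)$.  Suppose that $t\ge20+\diam\Sigma$ and that
  $z\in K_{x,t}$ for some $x\in\Sigma$.  We claim that for all non-empty
  $\Sigma_0,\Sigma_1\subseteq\Sigma$ and $h\in S'$,
  \begin{gather}
    \norm{B_{\Sigma_0}-B_{\Sigma_1}}\le\sqrt2/(t-2),\label{eq:slow}\\
    h(B_{\Sigma_0})\ne0\quad\Longrightarrow\quad m_{x'}\ge3/4
    \text{ for all }x'\in\Sigma.\label{eq:vote}
  \end{gather}
  For active $i=(n,g)$ we have $n>t-2\ge\diam\Sigma$, and
  $g^{-1}\Sigma\subseteq L_n$ by~\eqref{eq:visible}.  So the $i$th summand
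  of $B_{\Sigma_0}-B_{\Sigma_1}$ has norm at most $w_is_i/(t-2)$.  The
  summands are self-adjoint and anticommute, so the square of the sum is
  the sum of the squares.  This gives~\eqref{eq:slow}.

  Next let $x,x'\in\Sigma$.  If $c_i>0$ and $k_{i,x'}<1$, then $s_i=1$,
  and $(C_i+a_{i,x})^2\ge1/2$ by \eqref{eq:enlarged} and
  Lemma~\ref{lem:unbounded}.  Since $w_i^2\ge c_i$, we get
  $B_x^2\ge(1-m_{x'})/2$.  If $h(B_{\Sigma_0})\ne0$, then the spectrum of
  $B_x$ meets $(-1/3,1/3)$ by~\eqref{eq:slow}.  So $1-m_{x'}\le2/9$,
  which gives~\eqref{eq:vote}.

  \emph{Step 4: an asymptotically invariant path.}  Choose a continuous
  $\chi\colon[0,1]\to[0,1]$ supported in $(1/2,1]$ and equal to $1$ on
  $[3/4,1]$.  Let $\chi_\Sigma=\prod_{x\in\Sigma}\chi(m_x)$.  For
  $t\ge20+\diam\Sigma$ define
  $$
  \varphi_{\Sigma,t}\colon S\otimes S'\to J\otimes\cA_I,\qquad
  \varphi_{\Sigma,t}(h'\otimes h)=\chi_\Sigma\,\Theta_\nu(h')\,h(B_\Sigma).
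  $$
  On the support of $\chi_\Sigma$, the measure $\nu$ is defined and
  $\Sigma\subseteq\supp\nu$.  Thus $\nu$ lies in a fixed finite simplex,
  and $\Theta_\nu(h')$ is supported in $K_{x,t}$ for $x\in\Sigma$.  Over
  this compact set, $\nu$ and $\chi_\Sigma$ are continuous functions of
  $z$ and of finitely many $k_{i,x'}$.  Approximating
  $y\mapsto\Theta_y(h')$ on the simplex by finite sums of elementary
  tensors, we see that the formula defines an element of
  $J\otimes\cA_I$ that depends continuously on $t$.  By~\eqref{eq:vote},
  $\chi_\Sigma=1$ wherever this element is non-zero.  Hence
  $\varphi_{\Sigma,t}$ is a $*$-homomorphism.  By construction,
  $g\circ\varphi_{\Sigma,t}=\varphi_{g\Sigma,t}$.

  Let $\Sigma_0\subseteq\Sigma$.  At a point where
  $\varphi_{\Sigma_0,t}(h'\otimes h)$ or
  $\varphi_{\Sigma,t}(h'\otimes h)$ is non-zero, Step~3 applies and gives
  $\chi_{\Sigma_0}=\chi_\Sigma=1$.  By~\eqref{eq:slow},
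  \begin{equation}\label{eq:asymptotic}
    \varphi_{\Sigma_0,t}-\varphi_{\Sigma,t}\to0
    \quad\text{in the point-norm topology.}
  \end{equation}
  Choose a projection $p\in q+M_2(S\otimes S')$ such that $[p]-[q]$
  generates $\K_0(S\otimes S')$.  By \eqref{eq:asymptotic} for
  $\Sigma=\{1,g\}$, the path $p_t=\varphi_{\{1\},t}(p)$ is asymptotically
  invariant.  Lemma~\ref{lem:path} yields
  $\eta_0\in\KK^G(\C,J\otimes\cA_I)$.

  \emph{Step 5: finite subgroups.}  Let
  $j\colon J\otimes\cA_I\to\cA_G\otimes\cA_I$ be the inclusion.  We claim
  that $j\eta_0$ is a weak equivalence.  Let $H$ be a finite subgroup.
  The maps $\varphi_{H,t}$ are $H$-equivariant.  By
  \eqref{eq:asymptotic} and Lemma~\ref{lem:path}, $\eta_0$ restricts to
  $[q]-[\varphi_{H,t}(p)]$ for large $t$.

  We deform $\varphi_{H,t}$ equivariantly.  Let $y$ be the uniform measure
  on $H$.  First replace $\nu$ by $(1-\lambda)\nu+\lambda y$ for
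  $\lambda\in[0,1]$.  These measures are still supported in the ball of
  radius $\rho(t)$ about $1$, so Step~4 shows that we have a homotopy of
  $*$-homomorphisms.  By~\eqref{eq:vote}, it ends at
  $\Theta_y(h')h(B_H)$.  Next shrink the terms $s_ia_{i,x}$ linearly to
  $0$ and move $w$ and the $w_i$ linearly to $1$.  We arrive at
  $\Theta_y(h')\otimes\theta_I(h)$.  So $j\varphi_{H,t}$ is homotopic to
  the restriction of $\theta_G\otimes\theta_I$ to $S\otimes S'$.  This is
  invertible in $\KK^H$ by Lemma~\ref{lem:theta}, which proves the claim.

  The algebra $J\otimes\cA_I$ is proper, and $j\eta_0\Dirac$ is a weak
  equivalence.  Hence $j=j\eta_0\Dirac j'$ for some
  $j'\in\KK^G(J\otimes\cA_I,\Proj)$.  Then $\eta'=j'\eta_0$ satisfies
  $j\eta_0\Dirac\eta'=j\eta_0$, so $\eta'$ is a weak equivalence.  Thus
  $\eta'\Dirac$ is a weak equivalence between objects of $\CI$, and so it
  is invertible.  The composite $(\eta'\Dirac)^{-1}\eta'$ is a dual Dirac
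  morphism.
\end{proof}

\section{Consequences for the coarse assembly map}

A dual Dirac morphism is well known to give split injectivity of the
coarse assembly map.  It also gives surjectivity.

\begin{thm}\label{thm:CBC}
  A countable group with a dual Dirac morphism satisfies the coarse
  Baum-Connes conjecture.
\end{thm}

\begin{proof}
  Let $C^*(\abs G)=\ell^\infty(G,\Comp)\rtimes_rG$ be the Roe algebra,
  acting on $\ell^2(G)\otimes\mathcal H_0$.  The coarse assembly map is
  the Baum-Connes assembly map with coefficients $\ell^\infty(G,\Comp)$
  (\cite{Yu95,STY}).  If $\eta$ is a dual Dirac morphism, this map is
  injective, and its range is that of $\gamma=\Dirac\eta$ acting on
  $\K_*(C^*(\abs G))$ (\cite[Section~8]{MN}).  We show that $\gamma-1$
  acts as zero.

  Since $\gamma-1$ has index zero, it is represented by two unitary
  representations $\pi_\pm$ on a Hilbert space $\mathcal H$ with
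  $\pi_+(g)-\pi_-(g)$ compact.  It acts through the quasi-homomorphism
  $\Pi_\pm(au_g)=au_g\otimes\pi_\pm(g)$ with values in
  $C^*(\abs G)\otimes\Comp(\mathcal H)$.  Here $u_g$ is right translation.
  Let $\mathcal R$ be the Roe algebra of $G$ on
  $\ell^2(G)\otimes\mathcal H_0\otimes\mathcal H$.  The inclusion
  $C^*(\abs G)\otimes\Comp(\mathcal H)\to\mathcal R$ is a $\K$-theory
  isomorphism, because its restriction to a rank one corner is induced by
  an isometry covering the identity of $G$.  So we may view
  $(\Pi_+,\Pi_-)$ as a quasi-homomorphism to $\mathcal R$.

  We have $\Pi_\pm(a)=W_\pm^*(a\otimes1)W_\pm$ for the diagonal unitaries
  $W_\pm=\bigoplus_x\pi_\pm(x)$.  Each $\pi_+(x)^*\pi_-(x)$ lies in
  $1+\Comp(\mathcal H)$, so it equals $\exp(iY_x)$ for a compact
  self-adjoint $Y_x$ of norm at most $\pi$.  The operator
  $Y=\bigoplus_xY_x$ is a multiplier of $\mathcal R$.  Moreover,
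  $Y\Pi_-(a)\in\mathcal R$, since membership in $\mathcal R$ only requires
  each matrix entry of a finite propagation operator to be compact.  Hence
  $(\mathrm{Ad}(e^{isY})\circ\Pi_-,\Pi_-)$ is a homotopy from a degenerate
  quasi-homomorphism to $(\Pi_+,\Pi_-)$.
\end{proof}

\section{Expanders}
\label{sec:expanders}

Let $(X_n)$ be an expander, that is, a sequence of finite connected
graphs of bounded degree with $\abs{X_n}\to\infty$ and a uniform spectral
gap.  Write $M(\varphi)$ for the mean of an operator valued function
$\varphi$ on $X_n$.  The Poincar\'e inequality for the Hilbert space valued
functions $x\mapsto\varphi(x)\xi$ gives a constant $c$, independent of
$n$, with
\begin{equation}\label{eq:Poincare}
  \norm{M(\varphi^*\varphi)-M(\varphi)^*M(\varphi)}\le c\,(\Var_1\varphi)^2.
\end{equation}
A space $X$ \emph{weakly contains} the expander if there are $r$ and maps
$f_n\colon X_n\to X$ with two properties.  Adjacent vertices go to points
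at distance at most $r$.  For every $\rho$, the largest proportion of
$X_n$ that is mapped into a ball of radius $\rho$ tends to $0$.

\begin{prop}\label{pro:expander}
  A space that weakly contains an expander does not have property (KA).
\end{prop}

\begin{proof}
  Suppose it does.  Choose $\epsilon$ with $c\pi^2\epsilon^2<1$, and let
  $\rho$ belong to $\epsilon$ and $r$.  Choose $n$ such that every ball of
  radius $\rho$ receives less than half of $X_n$.  Apply
  Definition~\ref{def:KA} to $F=f_n(X_n)$ and let $b$ be one of the
  resulting Bott operators.  The unitaries
  $$
  u_s(x)=-\exp\bigl(\pi i((1-s)b_{f_n(x)}+sb)\bigr)\in1+A
  $$
  satisfy $\Var_1u_s\le\pi\epsilon$.  By \eqref{eq:Poincare} for $u_s$ and
  $u_s^*$, the means $M(u_s)$ form a path of invertible elements.  In an
  irreducible representation of $A$, we have $u_0(x)=1$ unless
  $k_{f_n(x)}\ne0$, and the latter happens for less than half of the
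  vertices.  So $\norm{M(u_0)-1}<1$.  But $M(u_1)=-\exp(\pi ib)$ generates
  $\K_1(A)\cong\Z$, a contradiction.
\end{proof}

\begin{cor}
  A countable group that weakly contains an expander has no dual Dirac
  morphism.  There is a closed aspherical manifold with fundamental group
  $G$ such that $\mu^*_{G,\C}$ is not an isomorphism.
\end{cor}

\begin{proof}
  The first claim follows from Theorem~\ref{thm:groups}.  Sapir constructs
  a closed aspherical manifold whose fundamental group contains an
  expander (\cite{Sapir}).  A torsion free group with compact classifying
  space has a dual Dirac morphism if $\mu^*_{G,\C}$ is an isomorphism
  (\cite{EM07}).
\end{proof}

\begin{cor}
  A separable, infinite dimensional Banach lattice satisfies the
  conditions of Theorem~\ref{thm:Banach} if and only if it has finite
  cotype.
\end{cor}

\begin{proof}
  Finite cotype implies Property (H) by~\cite{CW}.  Without finite
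  cotype, the lattice contains the spaces $\ell^\infty_n$ uniformly by the
  Maurey-Pisier theorem, and hence it contains an expander.
\end{proof}

For general Banach spaces finite cotype is not enough, since there is a
coarsely universal space of finite cotype (\cite{CL}).  We finish with the
co-assembly map of an expander itself.

\begin{thm}
  Let $X=\bigsqcup X_n$ be the sparse union of an expander consisting of
  $2k$-regular graphs whose girth tends to $\infty$.  Then $\mu^*_{X,\C}$
  is not injective.
\end{thm}

\begin{proof}
  By \eqref{eq:Poincare} and the Cauchy-Schwarz inequality, the mean is a
  $*$-homomorphism from $\bv(X,A)$ to
  $\prod(A\otimes\Comp)/\bigoplus(A\otimes\Comp)$.  So is evaluation at
  points $x_n\in X_n$.  We get two natural transformations
  $$
  M_*,\mathrm{ev}_*\colon\K_0(\bv(X,A))\to\prod\K_0(A)\Big/\bigoplus\K_0(A).
  $$
  Both functors factor through $\KK$, so $M_*$ and $\mathrm{ev}_*$ commute
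  with the action of $\KK$-classes.

  By Petersen's $2$-factor theorem, $X_n$ is the Schreier graph of a
  subgroup $\Gamma_n$ of the free group $F_k$.  Embed $F_k$ discretely in
  $\mathrm{PSL}_2(\R)$.  The surface $N_n=\Gamma_n\backslash\mathbb H^2$ is
  open and oriented, so it has an orthonormal frame.  The orbit maps
  $f_n\colon X_n\to N_n$ are uniformly Lipschitz.  The injectivity radius
  along $f_n(X_n)$ tends to $\infty$ with the girth.  Choose
  $R_n\to\infty$ so slowly that this radius exceeds $10R_n$ for large $n$,
  and that the largest proportion of $X_n$ mapped into an $R_n$-ball tends
  to $0$.

  For $v\in N_n$ within distance $2R_n$ of $f_n(x)$, let
  $\ell_v(x)\in T_vN_n=\R^2$ be the shortest vector with
  $\exp_v\ell_v(x)=f_n(x)$.  Let $p\colon\R^2\to M_2(\C)$ be a Lipschitz,
  projection valued function, equal to a constant $q$ outside the unit
  disc, such that $[p]-[q]$ generates $\K^0(\R^2)$.  Put
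  $p_n(x)(v)=p(\ell_v(x)/R_n)$, and extend this by $q$ to all $v$.  Since
  $\exp_v^{-1}$ is $1$-Lipschitz on $\mathbb H^2$, we have
  $\Var_1p_n\to0$.  So $[p_n]-[q]$ defines a class
  $\xi_0\in\K_0(\bv(X,A))$ for $A=\bigoplus C_0(N_n)$.

  The choice of $R_n$ gives $\norm{M(p_n)-q}\to0$, so $M_*\xi_0=0$.  On
  the other hand, $[p_n(x_n)]-[q]$ generates $\K^0(N_n)\cong\Z$.  By the
  universal coefficient theorem, some $\alpha\in\KK(A,\C)$ sends all these
  generators to $1$.  Let $\xi=\alpha_*\xi_0-1\in\K_0(\bv(X))$, where $1$
  is the class of a constant rank one projection.  Then $M_*\xi=-1$, so
  $\xi\neq0$, whereas $\mathrm{ev}_*\xi=0$.  Once the girth exceeds $3r$,
  with $r\ge1$, the complex $P_r(X_n)$ is homotopy equivalent to the graph
  $X_n$ (\cite{Ada}).  So classes in $\K^0(P_r(X_n))$ are determined by
  their rank, and $\iota(\xi)=0$.  Lemma~\ref{lem:sparse} completes the
  proof.
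\end{proof}

\end{document}
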